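\documentclass{amsart}

\usepackage{amssymb, amsmath, amsthm, enumerate}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[subsection]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\et}{\textup{\'et}}
\newcommand{\Sm}{\textup{Sm}}
\newcommand{\Ztr}{\Z_{\textup{tr}}}
\newcommand{\ol}{\overline}
\newcommand{\dfn}{\textbf}
\DeclareMathOperator{\Et}{Et}
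\DeclareMathOperator{\Tm}{Tm}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Tame Realization on the $\A^1$-Homotopy Theory of Schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the tame topological type is $\A^1$-invariant over every
Noetherian base scheme $S$. This gives a functor from the Morel--Voevodsky
category of $S$ to pro-spaces that requires no completion and that recovers
Isaksen's \'etale realization at the primes invertible on $S$. Over a perfect
field, its cohomology with finite coefficients is the universal
$\A^1$-invariant theory mapping to \'etale cohomology. Over an algebraically
closed field, this cohomology is finite and isomorphic to Suslin cohomology,
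also at the characteristic, as predicted by H\"ubner and Schmidt. Resolution
of singularities is not used.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A realization functor converts questions about the $\A^1$-homotopy category
$\cH(S)$ of \cite{MV} into questions of topology. For a general Noetherian
scheme $S$, Isaksen built such a functor out of the \'etale topological type
$\Et X$ \cite[Thm.~2.6 and Cor.~2.7]{I2}; see \cite{Q} for a profinite
version. It is homotopy invariant after $\Z/\ell$-completion, where $\ell$
must be invertible on $S$. Thus it carries no information at the residue
characteristics, and over $\Spec \Z$ no prime is available at all. The cause is
wild ramification: in characteristic $p$, Artin--Schreier covers make
$\Et \A^1$ very far from contractible.

The purpose of this paper is to remove the completion. We use a quotient
$\Et X \to \Tm X$, the tame topological type, which forgets only wild
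ramification at infinity. Our main result (Theorem \ref{thm:main}) is that
$\Tm$ defines a functor from $\cH(S)$ to pro-spaces for every Noetherian $S$.
It agrees with $\Et$ on proper schemes, and it agrees with $\Et$ on all
schemes after completion at an invertible prime.

Tame topologies are due to H\"ubner \cite{Hu1} and H\"ubner--Schmidt
\cite{HS}. The closest earlier results concern a \emph{regular} scheme over
an affine base \emph{of characteristic $p$}, and they \emph{assume resolution
of singularities}. Under these hypotheses, tame cohomology is homotopy
invariant \cite[Thm.~15.2]{HS}. Schmidt \cite{Sc} deduced the same for tame
homotopy groups and extended those groups to the $\A^1$-homotopy category.
Theorem \ref{thm:invariance} needs none of the three hypotheses. Proofs of
resolution in characteristic $p$ have been announced, for example in
\cite{Ti}, but nothing below depends on them.

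One may ask whether $\Tm$ forgets more than is necessary. Over a perfect field,
and for cohomology with finite coefficients, it does not: every map from an
$\A^1$-invariant theory to \'etale cohomology factors uniquely through tame
cohomology (Theorem \ref{thm:universal}). For a related description of maximal
homotopy invariant subsheaves by tameness, see \cite{ORZ}.

This universal property lets us identify what the realization computes. For
any separated $X$ of finite type over an algebraically closed field and any
$m \geq 1$, the groups $H^n(\Tm X, \Z/m)$ are finite and naturally isomorphic
to Suslin cohomology (Theorem \ref{thm:suslin}). For $m$ prime to the
characteristic, this is the theorem of Suslin and Voevodsky \cite{SV}. For
general $m$, H\"ubner and Schmidt constructed a comparison map assuming
resolution of singularities and conjectured that it is an isomorphism
\cite[\S~1]{HS}. Under the same assumption, the case $n=1$ is in \cite{GS},
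and finiteness of Suslin homology is in \cite{G}. We construct our isomorphism
directly and do not trace through the definition of the map in \cite{HS}.

The main tool is Proposition \ref{prop:valuation}, which reduces statements
about tame cohomology to valuation rings. Over a valuation ring, every
compactification of the affine line is a family of curves, and a proper curve
in characteristic $p$ has no $\F_p$-cohomology above degree one. Valuation
rings have served as a substitute for resolution before, notably in
\cite{KST} and \cite{KM}. For the results over a field we add Temkin's
inseparable local uniformization, the observation that Frobenius kills
residues modulo $p$, the rigidity argument of \cite{SV}, and Smith theory
applied to de Jong's alterations.

\subsection{Organization}

The applications come first and the machinery afterwards. Section
\ref{sctn:realization} defines the realization and states the main theorems.
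Section \ref{sctn:invariance} proves homotopy invariance, and Section
\ref{sctn:suslin} proves the universal property and the comparison with Suslin
homology. Section \ref{sctn:local} describes the points of the tame topology,
Section \ref{sctn:compact} computes tame cohomology by compactifications, and
Section \ref{sctn:quotient} treats quotients by finite groups. Logically,
Sections \ref{sctn:local} and \ref{sctn:compact} use only the definitions;
they are followed by Sections \ref{sctn:invariance}, \ref{sctn:quotient}, and
\ref{sctn:suslin}, in that order.

\subsection{Terminology}

The scheme $S$ is Noetherian, and $\Sm/S$ is the category of smooth separated
$S$-schemes of finite type. Spaces and complexes are treated
$\infty$-categorically. We write $F/m$ for the cone of $m$ on a complex $F$.
A space is \emph{truncated} if its homotopy groups vanish in large degrees, and
a complex is truncated if its cohomology is bounded below. A presheaf is
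truncated if its values are uniformly so.

A \emph{pro-space} is a pro-object of truncated spaces. It is determined by the
left exact functor that it corepresents, and colimits of pro-spaces are limits
of these functors. This is the homotopy theory of \cite{I1}; see \cite{BHH}
and \cite{Ho2}.

We use two facts about a topology generated by a class of finite families that
is stable under base change, on a category with finite limits. First, a
presheaf with \v{C}ech descent for these families is a sheaf
\cite[App.~C]{Ho1}. Second, the topology has enough points
\cite[VI.9.0]{SGA4}, so equivalences of truncated sheaves are detected on
stalks.

\section{Tame Realizations}
\label{sctn:realization}

Our site is a variant of the site of pairs of Merici, R\"ulling, and Saito
\cite{MRS}. It is convenient to give it by generators.

\begin{defn}
A \dfn{pair} $(X,X^+)$ is an $S$-morphism $X \to X^+$ of schemes of finite type
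over $S$. Maps of pairs are commutative squares. The \dfn{tame topology} on the
category $\cP$ of pairs is generated by the following covers of $(X,X^+)$:
\begin{enumerate}[(T1)]
\item $\{(U_i, X^+)\}$, where $\{U_i\}$ is a finite open cover of $X$;
\item $\{(X \times_{X^+} U_i, U_i)\}$, where $\{U_i \to X^+\}$ is a finite
covering family of \'etale maps;
\item $(X,P)$, where $X \to P \to X^+$ is a factorization with $P \to X^+$
proper;
\item $(X[z]/(z^n - f), X^+)$, where $f$ is a unit on $X$ and $n$ is invertible
on $X^+$.
\end{enumerate}
\end{defn}

Finite limits of pairs are formed componentwise, and each type of cover is
stable under base change. For a truncated space $K$, let $\Gamma_t(X,X^+;K)$ be
the space of sections of the constant sheaf $K$. For an abelian group $M$,
define $R\Gamma_t(X,X^+;M)$ and $H^n_t(X,X^+;M)$ in the same way.

\begin{defn}
For $X$ of finite type over $S$, the \dfn{tame topological type} $\Tm X$ is the
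pro-space with $\Map(\Tm X, K) = \Gamma_t(X,S;K)$.
\end{defn}

The \'etale topological type satisfies $\Map(\Et X,K) = \Gamma_\et(X,K)$
\cite[\S~5]{Ho2}, so Proposition \ref{prop:etale} provides a natural map
$\Et X \to \Tm X$. Extend both functors by colimits to presheaves of spaces on
$\Sm/S$.

\begin{thm} \label{thm:main}
Let $S$ be any Noetherian scheme.
\begin{enumerate}
\item The functor $\Tm$ inverts $\A^1$-local weak equivalences and induces a
colimit-preserving functor from $\cH(S)$ to pro-spaces.
\item If the prime $\ell$ is invertible on $S$, then $\Et F \to \Tm F$ is an
isomorphism on $\Z/\ell$-cohomology for every presheaf $F$.
\item The map $\Et X \to \Tm X$ is an equivalence if $X$ is proper over $S$ or
if $S$ is a $\Q$-scheme.
\end{enumerate}
\end{thm}

\begin{proof}
We have $\Map(\Tm F, K) = \Map(F, \Gamma_t(-,S;K))$. So (1) asks that the
truncated presheaf $\Gamma_t(-,S;K)$ be an $\A^1$-invariant Nisnevich sheaf. By
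Lemma \ref{lem:points}, the functor $X \mapsto (X,S)$ takes Nisnevich covers to
tame covers, because the rings $A$ occurring there are henselian. This functor
also preserves fiber products, which gives descent. Invariance is Theorem
\ref{thm:invariance}. Parts (2) and (3) follow from Proposition
\ref{prop:etale}.
\end{proof}

Parts (1) and (2) together imply the homotopy invariance of completed \'etale
realization in \cite{I2}.

\begin{rem}
One can also work on the point-set level. By \cite[Thm.~7.9.8]{C}, the
restriction of $\Tm$ to $\Sm/S$ is represented by a strict functor to
pro-simplicial sets. By \cite[Prop.~2.3]{D} and Theorem \ref{thm:main}, this
extends to a left Quillen functor from the $\A^1$-local projective model
structure to the uncompleted model structure of \cite{I1}.
\end{rem}

When $S$ is affine of characteristic $p$, the pro-space $\Tm X$ is the homotopy
type of the site $(X/S)_t$ of \cite{HS} (Proposition \ref{prop:HS}). Theorem
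\ref{thm:invariance} therefore has the following consequence.

\begin{cor}
Let $S$ be affine of characteristic $p$, and let $X$ be of finite type over
$S$. The projection $\A^1_X \to X$ induces isomorphisms on the tame homotopy
groups of \cite{HS} and on tame cohomology with any locally constant
coefficients.
\end{cor}

Now let $S = \Spec k$ for a perfect field $k$ of characteristic $p > 0$. Fix a
finite abelian group $\Lambda$, and write
\[
\cT(X) = R\Gamma_t(X,k;\Lambda), \qquad \cE(X) = R\Gamma_\et(X,\Lambda).
\]

\begin{thm} \label{thm:universal}
Let $F$ be an $\A^1$-invariant Nisnevich sheaf of complexes on $\Sm/k$. Then
$\RHom(F,\cT) \to \RHom(F,\cE)$ is a quasi-isomorphism.
\end{thm}

For instance, let $\rho$ be any colimit-preserving functor from $\cH(k)$ to
pro-spaces with a natural map $\Et X \to \rho X$ for smooth $X$. The theorem
says that the induced map on $\Lambda$-cochains factors uniquely through the
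cochains of $\Tm X$.

For $X$ separated and of finite type over $k$, let $\Ztr(X)$ be the presheaf of
finite correspondences to $X$ on $\Sm/k$, and let
$C_*X = \Ztr(X)(- \times \Delta^\bullet)$ \cite{MVW}. \dfn{Suslin homology}
$H_n^S(X,\Lambda)$ and \dfn{Suslin cohomology} $H^n_S(X,\Lambda)$ are the
homology and cohomology of $C_*X(k)$ with coefficients in $\Lambda$.

\begin{thm} \label{thm:suslin}
Let $k$ be algebraically closed of characteristic $p>0$, and let $X$ be
separated and of finite type over $k$. For all $m \geq 1$ and $n \geq 0$ there
is a natural isomorphism
\[
H^n(\Tm X, \Z/m) \cong H^n_S(X,\Z/m).
\]
These groups are finite. If $m$ is a power of $p$, they vanish for $n>\dim X$.
\end{thm}

Both theorems are proved in Section \ref{sctn:suslin}. Combining the second
with Theorem \ref{thm:main}(3) gives a statement that does not mention the tame
topology.

\begin{cor}
For $k$ and $X$ as in Theorem \ref{thm:suslin}, the groups $H_n^S(X,\Z/m)$ are
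finite for every $m$. If $X$ is proper, with arbitrary singularities, then
$H_n^S(X,\Z/m)$ is dual to $H^n_\et(X,\Z/m)$.
\end{cor}

\section{Homotopy Invariance for the Tame Topological Type}
\label{sctn:invariance}

The base $S$ is again arbitrary. We use the local pairs $(A,A^+)$ of Definition
\ref{defn:local}, which are the points of the tame topology. Sheaves are
evaluated on them by passing to the colimit.

\begin{thm} \label{thm:invariance}
For every pair $(X,X^+)$ and every truncated space $K$, the map
\[
\Gamma_t(X,X^+;K) \to \Gamma_t(\A^1_X,X^+;K)
\]
is an equivalence.
\end{thm}

We treat torsors, rational coefficients, and finite coefficients in turn. The
multiplicative group is included for use in Corollary \ref{cor:purity}.

\begin{lem} \label{lem:torsor}
Let $(A,A^+)$ be a local pair. Suppose either that $C = \A^1$ and $G$ is any
group, or that $pA=0$, $C = \Gm$, and $G = \Z/p$. Then every tame $G$-torsor on
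$(C_A,A^+)$ is trivial.
\end{lem}

\begin{proof}
By Proposition \ref{prop:etale}, such a torsor is an \'etale $G$-torsor
$T \to C_A$ that becomes trivial on every local pair mapping to $(C_A,A^+)$. In
particular, the section $t=1$ of $C_A$ lifts to a section $s$ of
$T \to \Spec A$.

Let $\Omega$ be an algebraically closed field over $A$. As $C_\Omega$ is
normal, $T_\Omega$ is induced from a connected finite Galois cover. The maximal
tame extension of $\Omega((1/t))$ and its valuation ring form a local pair over
$(C_A,A^+)$, so this cover is tamely ramified at $\infty$. If $C = \Gm$, it is
likewise tame at $0$, and so is unramified at both points. In either case it is
trivial by the Riemann--Hurwitz formula.

Let $T^0 \subset T$ be the union of those connected components of fibers of
$T \to \Spec A$ that meet $s$. Since $T$ is smooth over $A$, this subset is
open \cite[15.6.5]{EGA}. The map $T^0 \to C_A$ is \'etale and is an isomorphism
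on geometric fibers over $A$. Hence it is an isomorphism, and $T$ is trivial.
\end{proof}

\begin{lem} \label{lem:rational}
For every affine scheme $X$, we have
$H^*_\et(X,\Q) \cong H^*_\et(\A^1_X,\Q)$.
\end{lem}

\begin{proof}
By a limit argument, assume that $X$ is reduced and of finite type over $\Z$.
On a connected normal scheme with generic point $j$ we have $Rj_*\Q = \Q$, so
the cohomology is $\Q$ in degree zero. This settles the normal case. In
general, the normalization $X' \to X$ is finite and is an isomorphism outside a
nowhere dense closed subscheme $Z$ with preimage $Z'$. The sequence of direct
images
\[
0 \to \Q_X \to \Q_{X'} \oplus \Q_Z \to \Q_{Z'} \to 0
\]
is exact, and so is its analogue over $\A^1_X$. Finite maps have no higher
direct images, so induction on dimension finishes the proof.
\end{proof}

\begin{prop} \label{prop:mod-p}
Let $\ell$ be a prime. Suppose either that $C = \A^1$, or that $C = \Gm$ and
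$\ell = 0$ on $S$. Then
$R\Gamma_t(X,X^+;\F_\ell) \cong R\Gamma_t(C_X,X^+;\F_\ell)$ for every pair.
\end{prop}

\begin{proof}
By Proposition \ref{prop:valuation}, it is enough to check this on a local pair
$(W,V)$ in which $V \subset W$ are valuation rings with the same fraction
field. If $\ell$ is invertible in $V$, then $C = \A^1$ and both sides are
\'etale cohomology by Proposition \ref{prop:etale}. Here the result is
\cite[XV.2.2]{SGA4}.

Otherwise, $\ell = p$ is the residue characteristic of $V$, and the left side
is $\F_p$. On the right, $H^0 = \F_p$ since $C_W$ is connected, and $H^1 = 0$
by Lemma \ref{lem:torsor}. The ring $W$ is a filtered union of rings $V[1/f]$,
so it remains to show that $H^n_t(C_{V[1/f]},V;\F_p) = 0$ for $n \geq 2$.

The scheme $C_{V[1/f]}$ is the complement of an effective Cartier divisor in
$\PP^1_V$. By Proposition \ref{prop:compact}, the group in question is a
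colimit of groups $H^n_\et(P_s,\F_p)$, where $P_s$ is the closed fiber of a
blow-up $P$ of $\PP^1_V$. Since $P$ is integral and proper over a valuation
ring, $P_s$ has the same dimension as the generic fiber
\cite[Tag~0B2J]{St}. So $P_s$ is a proper curve over a separably closed field
of characteristic $p$, and $H^n_\et(P_s,\F_p)=0$ for $n \geq 2$
\cite[X.5.2]{SGA4}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:invariance}]
Both sides are truncated tame sheaves in $(X,X^+)$. It therefore suffices to
show that $\Gamma_t(Y;K) \simeq K$ for $Y = (\A^1_A,A^+)$, where $(A,A^+)$ is a
local pair. We apply Lemma \ref{lem:acyclic}. The scheme $\A^1_A$ is connected,
and torsors are trivial by Lemma \ref{lem:torsor}.

Consider the abelian groups $M$ with $H^n_t(Y;M) = 0$ for all $n>0$. They
include $\F_\ell$ by Proposition \ref{prop:mod-p}, and $\Q$ by Proposition
\ref{prop:etale} and Lemma \ref{lem:rational}. They are closed under
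extensions, and under filtered colimits because the topology is generated by
finite families. So they include all torsion groups and all rational vector
spaces. Since $H^0_t(Y;M) = M$ is exact in $M$, the sequence
$0 \to M \to M_\Q \to M_\Q/M \to 0$ handles torsion-free groups. Every group is
an extension of a torsion-free group by a torsion group.
\end{proof}

\begin{cor} \label{cor:purity}
Let $k$ be perfect of characteristic $p$, and let $U$ be a dense open subscheme
of $X$ in $\Sm/k$. Then $R\Gamma_t(X,k;\F_p) \cong R\Gamma_t(U,k;\F_p)$.
\end{cor}

\begin{proof}
Since $k$ is perfect, we may stratify and assume that $Z = X - U$ is smooth of
pure codimension $c>0$. In $\cH(k)$, the quotient $X/U$ is the Thom space of
the normal bundle \cite[Thm.~3.2.23]{MV}. By Theorem \ref{thm:main}(1) and
Zariski descent, we are reduced to the inclusion of $Z \times (\A^c - 0)$ in
$Z \times \A^c$. Cover $\A^c - 0$ by the $c$ open sets $\{x_i \neq 0\}$. Every
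intersection of them has the form $\Gm^a \times \A^{c-a}$. By Proposition
\ref{prop:mod-p}, its product with $Z$ has the cohomology of $Z$. The nerve of
the cover is a simplex, so the same holds for $Z \times (\A^c - 0)$.
\end{proof}

\section{Tame Cohomology and Suslin Homology}
\label{sctn:suslin}

In this section, $k$ is perfect of characteristic $p>0$. For a presheaf of
complexes $F$ on $\Sm/k$, put $\cT(F) = \RHom(F,\cT)$ and
$\cE(F) = \RHom(F,\cE)$. For $X$ of finite type over $k$, let $\Z[X]$ be the
free abelian presheaf on $\Hom(-,X)$, restricted to $\Sm/k$.

Temkin's inseparable local uniformization \cite[Thm.~1.3.2]{T2} implies that
every perfect valuation ring $W$ over $k$ is a filtered union of smooth
$k$-subalgebras $R$; see also \cite[\S~4]{AD}. We set $F(W) = \colim F(R)$.
Valuation pairs are defined in Definition \ref{defn:valuation}. Over $k$, both
rings in such a pair are perfect henselian valuation rings.

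\begin{lem} \label{lem:test}
Let $F$ be a presheaf of complexes on $\Sm/k$.
\begin{enumerate}
\item If $F(W) \simeq 0$ for every perfect henselian valuation ring $W$, then
$\cT(F) \simeq 0$.
\item If $F(V) \to F(W)$ is a quasi-isomorphism for every valuation pair
$(W,V)$, then $\cT(F) \cong \cE(F)$.
\item If $F(W) \simeq 0$ for every valuation ring with algebraically closed
fraction field, then $\cE(F) \simeq 0$.
\item For any $X$ of finite type over $k$, we have $\cT(\Z[X]) \cong \cT(X)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $F^\flat$ and $F^+$ be the derived left Kan extensions of $F$ to $\cP$
along $X \mapsto (X,k)$ and $X \mapsto (X,X)$. Let $E = R\Gamma_t(-;\Lambda)$.
Then $\RHom(F^\flat,E) = \cT(F)$, and $\RHom(F^+,E) = \cE(F)$ by Proposition
\ref{prop:etale}. The natural map $F^+ \to F^\flat$ induces
$\cT(F) \to \cE(F)$. On a valuation pair, we have
\[
F^\flat(W,V) = F(W), \qquad F^+(W,V) = F(V).
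\]
Indeed, these formulas hold for representable $F$, and both sides preserve
colimits. So (1) and (2) follow from Proposition \ref{prop:valuation}. So does
(4), since $\Z[X]^\flat \to \Z[(X,k)]$ is an isomorphism on valuation pairs.

For (3), extend $F$ to all schemes of finite type and argue in the same way
with the $h$-topology. Its points are the valuation rings with algebraically
closed fraction field \cite{GK}, and $\cE$ is an $h$-sheaf
\cite[Thm.~5.4]{BM}.
\end{proof}

A Nisnevich sheaf $h$ of abelian groups is \dfn{strictly $\A^1$-invariant} if
all its Nisnevich cohomology presheaves are $\A^1$-invariant. We need the
following results of Morel; see \cite{HK} for the presentation lemma that they
require when $k$ is finite.
\begin{enumerate}[(M1)]
\item The homology sheaves of an $\A^1$-invariant Nisnevich sheaf of complexes
are strictly $\A^1$-invariant \cite[\S~6.2]{Mo1}.
\item A strictly $\A^1$-invariant sheaf $h$ is unramified. That is, for smooth
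connected $T$, the group $h(T)$ is the intersection in $h(k(T))$ of the
subgroups $h(\cO_{T,x})$ with $x$ of codimension one \cite[\S~2.1]{Mo2}.
\item A pointed map from $\Gm$ to an abelian sheaf with $\A^1$-invariant $H^0$
and $H^1$ factors through the symbol $\Gm \to K_1^{MW}$
\cite[Thm.~3.37]{Mo2}. In $K_1^{MW}$ we have $[a^n] = n_\epsilon[a]$, where
$n_\epsilon - n$ is a multiple of $\langle -1 \rangle - 1$
\cite[Lem.~3.14]{Mo2}.
\end{enumerate}

\begin{lem} \label{lem:frobenius}
Let $h$ be strictly $\A^1$-invariant and killed by $p$. If $V$ is a perfect
valuation ring over $k$ with fraction field $L$, then $h(V) \to h(L)$ is
bijective.
\end{lem}

\begin{proof}
Injectivity follows from (M2). For surjectivity, let $R \subset V$ be a smooth
subalgebra with fraction field $L_0$. Then $R^{1/p} \subset V$ is smooth as
well. We show that the image of $h(L_0)$ in $h(L_0^{1/p})$ lies in
$h(R^{1/p})$. Let $\cO$ be the local ring of $R$ at a point $x$ of codimension
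one. By (M2) and the exact sequence $h(\cO) \to h(L_0) \to H^1_x(\cO,h)$, it
suffices to show that
\[
H^1_x(\cO,h) \to H^1_x(\cO^{1/p},h)
\]
is zero.

The residue field $\kappa$ of $\cO$ is separable over $k$. Hence the
henselization of $\cO$ is $k$-isomorphic to that of $\kappa[t]$ at $t=0$.
Taking $p$th roots gives a compatible isomorphism for $\cO^{1/p}$. By excision
and the vanishing of $H^1(\A^1_\kappa,h)$, our map becomes
\[
h(\kappa[t^{\pm 1}])/h(\kappa) \to
h(\kappa^{1/p}[t^{\pm 1/p}])/h(\kappa^{1/p}).
\]
This factors through the endomorphism of the source induced by
$t \mapsto t^p$.

An element of the source is represented by a pointed map
$\phi: \Gm \to h' = h(T \times -)$, where $T$ is smooth with function field
$\kappa$. The sheaf $h'$ is $\A^1$-invariant. So is $H^1(-,h')$, since it
injects into $H^1(T \times -,h)$ by the Leray spectral sequence. Thus (M3)
applies. The element $\langle -1 \rangle - 1$ is zero when $p=2$, and it is
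killed by $2$ in $GW(\F_p)$ when $p$ is odd. Since $h'$ is killed by $p$, we
get $\phi(t^p) = p\,\phi(t) = 0$.
\end{proof}

\begin{prop} \label{prop:universal}
If the Nisnevich homology sheaves of $F/p$ are strictly $\A^1$-invariant, then
$\cT(F) \cong \cE(F)$.
\end{prop}

\begin{proof}
If $\Lambda$ has order prime to $p$, then $\cT = \cE$. So assume that $\Lambda$
is a $p$-group. Then $p$ acts nilpotently on the cone of $\cT(F) \to \cE(F)$,
and it suffices to treat $F/p$. Let $(W,V)$ be a valuation pair with fraction
field $L$. As $V$ and $W$ are henselian, the homology groups of $(F/p)(V)$ and
$(F/p)(W)$ are $h(V)$ and $h(W)$, where $h$ runs through the homology sheaves.
Both equal $h(L)$ by Lemma \ref{lem:frobenius}. Now use Lemma
\ref{lem:test}(2).
\end{proof}

Theorem \ref{thm:universal} follows from this proposition and (M1).

From now on, $k$ is algebraically closed, and $X$ is separated and of finite
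type. Let $W$ be a perfect henselian valuation ring over $k$ with fraction
field $L$. Write $G_L$ for the absolute Galois group of $L$, and $\ol{W}$ for
the integral closure of $W$ in $\ol{L}$, which is a valuation ring.

\begin{lem} \label{lem:cycles}
We have $\Ztr(X)(W) = \Z[X(\ol{W})]^{G_L}$.
\end{lem}

\begin{proof}
Pullback of finite correspondences along dominant maps is injective and is
computed at generic points. So $\Ztr(X)(W)$ is a subgroup of the group of
zero-cycles on $X_L$, which is $\Z[X(\ol{L})]^{G_L}$ since $L$ is perfect. Each
component of a cycle in this subgroup has closure in $X_W$ finite over $W$.
Conversely, a closure that is finite over $W$ is also flat, hence of finite
presentation. It then descends to a closed subscheme of some $X_R$ that is
finite and flat over $R$, and this defines a correspondence. Finally, since $X$
is separated, a closed point of $X_L$ has finite closure exactly when its
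geometric points extend to $\ol{W}$.
\end{proof}

\begin{lem} \label{lem:symmetric}
Let $X \to X'$ be a map of quasi-projective $k$-schemes. Suppose that
\[
\cT\Big(\prod_i \Sym^{n_i} X'\Big) \to \cT\Big(\prod_i \Sym^{n_i} X\Big)
\]
is a quasi-isomorphism for all finite sequences $(n_i)$. Then so is
$\cT(\Ztr(X')) \to \cT(\Ztr(X))$.
\end{lem}

\begin{proof}
Let $N(X)$ be the presheaf of commutative monoids $\coprod_n \Sym^n X$, and let
$\Z_h(X)$ be the $h$-sheaf of abelian groups generated by $X$. Given a presheaf
on $\Sm/k$, we may Kan extend it to all schemes of finite type and
$h$-sheafify. This does not change its values on valuation rings with
algebraically closed fraction field. On such rings, the maps
$\Z[X] \to \Ztr(X)$ and $X^n/\Sigma_n \to \Sym^n X$ are bijective, where
$X^n/\Sigma_n$ is the presheaf quotient. They thus become isomorphisms of
$h$-sheaves, and we obtain natural additive maps
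\[
\Ztr(X) \to \Z_h(X) \leftarrow N(X).
\]

Any $h$-sheaf $E$ of sets satisfies $E(W) = E(\ol{W})^{G_L}$. To see this,
write $\ol{W}$ as a union of finite $G_L$-stable $W$-algebras $W_1$. They are
free over $W$. If $G_1$ is the Galois group of the fraction field of $W_1$,
then $\Spec W_1 \to \Spec W$ and
$\coprod_{G_1} \Spec W_1 \to \Spec (W_1 \otimes_W W_1)$ are finite, finitely
presented, and surjective. Hence $E(W) = E(W_1)^{G_1}$, and we pass to the
colimit.

By Lemma \ref{lem:cycles}, it follows that $\Ztr(X)(W) = \Z_h(X)(W)$. Moreover,
$N(X)(W) = N(X)(\ol{W})^{G_L} = \N[X(\ol{W})]^{G_L}$ is a free commutative
monoid with group completion $\Z_h(X)(W)$.

For a commutative monoid $M$, let $B(M)$ be the bar complex computing the
homotopy colimit of $\Z^r$ over all maps $\N^r \to M$. As a functor of $M$,
each term of $B(M)$ is a direct sum of functors $\Z[M^r]$. The natural map from
$B(M)$ to the group completion is a quasi-isomorphism when $M$ is free. This is
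clear for $M = \N^s$, where the index category has a final object, and it
passes to filtered colimits.

Lemma \ref{lem:test}(1) now gives natural quasi-isomorphisms
\[
\cT(\Ztr(X)) \cong \cT(\Z_h(X)) \cong \cT(B(N(X))).
\]
The terms of $B(N(X))$ are direct sums of presheaves
$\Z[\prod_i \Sym^{n_i} X]$, so we conclude by Lemma \ref{lem:test}(4).
\end{proof}

\begin{prop} \label{prop:transfers}
The map $\cT(\Ztr(X)) \to \cT(X)$ is a quasi-isomorphism, and $\cT(X)$ has
finite cohomology groups. If $\Lambda$ is a $p$-group, they vanish above degree
$\dim X$.
\end{prop}

\begin{proof}
Let $Q(X)$ be the cone of $\Z[X] \to \Ztr(X)$. The first claim says that
$\cT(Q(X)) \simeq 0$. Lemmas \ref{lem:cycles} and \ref{lem:test}(3) show that
$\cE(Q(X)) \simeq 0$. If $\Lambda$ has order prime to $p$, we are done, by the
finiteness of \'etale cohomology. By d\'evissage, assume that $\Lambda = \F_p$.

Suppose first that $X$ is proper. By Lemma \ref{lem:cycles} and the valuative
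criterion, $Q(X)$ satisfies the hypothesis of Lemma \ref{lem:test}(2). Hence
$\cT(Q(X)) \cong \cE(Q(X)) \simeq 0$. Also $\cT(X) = \cE(X)$ has finite
cohomology, vanishing above $\dim X$ \cite[XIV.1.2 and X.5.2]{SGA4}.

Suppose next that $X = U/G$, where $G$ is a finite group acting on a smooth
projective variety $Y$, and $U \subset Y$ is a dense $G$-stable open subscheme.
A product of symmetric powers of $U/G$ has the form $U^n/G'$, where $G'$ is a
product of wreath products. The same product for $Y/G$ is $Y^n/G'$. By
Proposition \ref{prop:quotient} and Lemma \ref{lem:symmetric}, the inclusion
$U/G \to Y/G$ induces quasi-isomorphisms on both $\cT(-)$ and $\cT(\Ztr(-))$.
This case therefore follows from the proper case.

For general $X$, we use induction on dimension. Choose a compactification
$\ol{X}_j$ of each reduced irreducible component $X_j$. By
\cite[Thm.~7.3]{dJ}, there are a smooth projective variety $Y_j$, a finite
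group $G_j$ acting on it, and an invariant alteration $Y_j \to \ol{X}_j$ such
that $k(Y_j)^{G_j}$ is purely inseparable over $k(X_j)$. Let $U_j$ be the
preimage of $X_j$, and let $X' = \coprod U_j/G_j$. The map $X' \to X$ is
proper. It is a universal homeomorphism outside a nowhere dense closed
subscheme $Z$, whose preimage $Z'$ is also nowhere dense.

For a perfect valuation ring $W$, the map $X'(W) - Z'(W) \to X(W) - Z(W)$ is
bijective. Indeed, the generic point lifts uniquely because its field is
perfect, and the lift extends by properness. This applies to $\ol{W}$ too. So,
for henselian $W$, both $\Z[-](W)$ and $\Ztr(-)(W)$ take the square formed by
$Z'$, $X'$, $Z$, $X$ to a homotopy pushout. Lemma \ref{lem:test} gives an exact
triangle
\[
\cT(X) \to \cT(X') \oplus \cT(Z) \to \cT(Z')
\]
and a compatible one for $\cT(\Ztr(-))$. All the claims hold for $X'$ by the
previous case and for $Z$ and $Z'$ by induction. Since $\dim Z' < \dim X$, they
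hold for $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:suslin}]
Take $\Lambda = \Z/m$, and consider the natural maps
\[
\cT(X) \leftarrow \cT(\Ztr(X)) \leftarrow \cT(C_*X) \to \Hom(C_*X(k),\Z/m),
\]
the last of which is evaluation at $\Spec k$. The first is a quasi-isomorphism
by Proposition \ref{prop:transfers}, which also gives finiteness and vanishing.
The second is one because $\cT$ is $\A^1$-invariant and each map
$\Ztr(X) \to \Ztr(X)(- \times \Delta^n)$ is an $\A^1$-homotopy equivalence.

Let $F$ be the cone of the map from the constant presheaf $C_*X(k)$ to $C_*X$.
It remains to show that $\cT(F) \simeq 0$. The homology presheaves of $F$ and
of its reductions are homotopy invariant presheaves with transfers. Their
Nisnevich sheafifications are strictly $\A^1$-invariant
\cite[Thm.~13.8]{MVW}, so $\cT(F) \cong \cE(F)$ by Proposition
\ref{prop:universal}. Since $m$ kills $\cE(F)$, it is enough to show that
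$\cE(F/m) \simeq 0$.

Let $h$ be a homology presheaf of $F/m$. It is killed by $m$, and $h(k)=0$. By
Lemma \ref{lem:test}(3), we need $h(W) = 0$ whenever $W$ has algebraically
closed fraction field $\Omega$. Such a $W$ is henselian, so $h(W)$ injects into
$h(\Omega)$ by (M2). We prove that $h(\Omega) = 0$ by the rigidity argument of
\cite{SV}.

Passing to colimits extends $h$ to a homotopy invariant presheaf with transfers
on $\Sm/\Omega$. An element of $h(\Omega)$ has the form $\eta^*s$, where $T$ is
smooth, connected, and affine over $k$, $s \in h(T)$, and $\eta \in T(\Omega)$.
Choose $t_0 \in T(k)$. There is a smooth connected affine curve $C$ over
$\Omega$, with a map to $T_\Omega$ and points $c$, $c_0$ mapping to $\eta$,
$t_0$. The group $H_0^S(C,\Z)$ is the Picard group of the smooth completion of
$C$ relative to its reduced boundary \cite[Thm.~7.16]{MVW}. Its degree zero
part is the group of $\Omega$-points of a semiabelian variety. This group is
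divisible by $m$, even when $p$ divides $m$. Hence $[c]-[c_0]$ acts as zero on
$h(C)$. So $\eta^*s = t_0^*s$, which comes from $h(k) = 0$.
\end{proof}

\section{Local Pairs}
\label{sctn:local}

We return to a general base $S$ and describe the points of the tame topology.
The description parallels those in \cite{T1} and \cite{Hu1}.

Any morphism $X \to X^+$ of quasi-compact quasi-separated $S$-schemes is a
cofiltered limit of pairs with affine transition maps. We extend presheaves on
$\cP$ to such morphisms by taking colimits, and we write $E(A,A^+)$ for
$E(\Spec A,\Spec A^+)$. The extension of a truncated sheaf has descent for
finitely presented covers of types (T1)--(T4). This is because such covers come
from a finite stage, and filtered colimits commute with totalizations of
uniformly truncated objects.

\begin{defn} \label{defn:local}
An inclusion of rings $A^+ \subset A$ over $S$ is a \dfn{valuative pair} if
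$A^+$ is local and every element of $A - A^+$ is a unit whose inverse lies in
$A^+$. It is a \dfn{local pair} if in addition $A^+$ is strictly henselian and
every unit of $A$ has an $n$th root for each $n$ invertible in $A^+$.
\end{defn}

In a valuative pair, the non-units of $A$ lie in the maximal ideal of $A^+$.
Thus $A$ is local, its maximal ideal $\m$ lies in $A^+$, and $A = A^+_\m$. The
ring $V = A^+/\m$ is a valuation ring of $\kappa = A/\m$, and
$A^+ = A \times_\kappa V$. Conversely, the preimage of a valuation ring of the
residue field of a local ring always gives a valuative pair.

If $A^+$ is henselian, then so are $V$ and $A$; for $A$, note that being
henselian along $\m$ depends only on $\m$ as a non-unital ring
\cite[Tag~09XI]{St}. For a local pair, $\kappa$ has no tame extensions. Its
absolute Galois group is then pro-$p$, where $p$ is the residue characteristic
of $A^+$, and is trivial if that characteristic is zero \cite[\S~5.3]{EP}.

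\begin{lem} \label{lem:points}
The points of the tame topology are the local pairs. In particular, a family is
covering if every map from a local pair lifts to one of its members. If $E$ is
a truncated sheaf and $X \to P \to X^+$ is a factorization with $P \to X^+$
proper or integral, then $E(X,X^+) \simeq E(X,P)$.
\end{lem}

\begin{proof}
A point is a pro-object of $\cP$ over which every generating cover splits. By
(T1) and (T2), it is pro-affine and is given by a ring map $A^+ \to A$ with $A$
local and $A^+$ strictly henselian. Applying (T3) to $P = \Spec A^+/(a)$, for
$a$ in the kernel, shows that this map is injective. Applying (T3) to the point
$[1:f]$ of $P = \PP^1_{A^+}$ shows that $f$ or $f^{-1}$ lies in $A^+$. Finally,
(T4) supplies the roots.

Conversely, covers of types (T1), (T2), and (T4) clearly split over a local
pair. For (T3), the $\kappa$-point of $P$ extends to a $V$-point. An affine
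open subscheme of $P$ containing the image of the closed point of $\Spec V$
contains the images of $\Spec V$ and $\Spec A$. So the two maps glue to a point
of $P$ with values in $A^+ = A \times_\kappa V$.

The diagonal of a cover of type (T3) is again of type (T3). Such a cover is
therefore bijective on local pairs, which gives the last claim on $\cP$. The
general case follows by writing $P$ as a limit of proper $X^+$-schemes of
finite presentation with affine transition maps.
\end{proof}

\begin{prop} \label{prop:etale}
There is a natural map $\Gamma_t(X,X^+;K) \to \Gamma_\et(X,K)$ with the
following properties.
\begin{enumerate}
\item It is an equivalence if $X \to X^+$ is proper, if $X^+$ is a $\Q$-scheme,
or if $K$ is a set.
\item For $K = BG$ it is fully faithful, and the torsors in its image are
trivial on every local pair over $(X,X^+)$.
\item If each positive residue characteristic of $X^+$ acts invertibly on $M$,
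then $R\Gamma_t(X,X^+;M) \cong R\Gamma_\et(X,M)$.
\end{enumerate}
\end{prop}

\begin{proof}
Each generating cover induces an \'etale cover of $X$. Hence
$(X,X^+) \mapsto \Gamma_\et(X,K)$ is a tame sheaf, and this gives the map. On a
local pair it is $K \to \Gamma_\et(\Spec\kappa,K)$, because $A$ is henselian.
The description of the Galois group of $\kappa$ proves everything except the
proper case. In that case we may take $X^+ = X$ by Lemma \ref{lem:points}. By
(T2), $U \mapsto \Gamma_t(U,U;K)$ is an \'etale sheaf on $X$. Its stalks are
$K$, since $(A,A)$ is a local pair for every strictly henselian $A$.
\end{proof}

\begin{lem} \label{lem:acyclic}
Let $Y = (X,X^+)$ with $X$ connected and non-empty. Suppose that every tame
torsor on $Y$ under a constant group is trivial and that $H^n_t(Y;M) = 0$ for
all $n > 0$ and all $M$. Then $\Gamma_t(Y;K) \simeq K$ for every truncated $K$.
\end{lem}

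\begin{proof}
The claim holds for sets, for spaces $BG$, and for Eilenberg--Mac\,Lane spaces.
The functor $\Gamma_t(Y;-)$ preserves finite limits. Taking fibers of
$K \to \pi_0K$ and then of $K \to B\pi_1K$ reduces us to simply connected $K$.
Such a space has a finite principal Postnikov tower.
\end{proof}

\begin{lem} \label{lem:strict}
Let $(A,A^+)$ be valuative, with $A^+$ strictly henselian of residue
characteristic $p>0$. Let $A'$ be a local ring that is integral over $A$. Then
$R\Gamma_t(A',A^+;\F_p) = \F_p$.
\end{lem}

\begin{proof}
Let $A'^+$ be the integral closure of $A^+$ in $A'$. Every element of $\m A'$
satisfies a monic equation with lower coefficients in $\m \subset A^+$. So the
maximal ideal of $A'$, which is the radical of $\m A'$, lies in $A'^+$. It
follows that $A'^+$ is the preimage of the integral closure of $V$ in the
residue field of $A'$. This closure is a valuation ring since $V$ is henselian.
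Thus $(A',A'^+)$ is valuative, and $A'^+$ is strictly henselian. By Lemma
\ref{lem:points}, we may replace $A^+$ with $A'^+$ and assume that $A'=A$.

The maximal tame extension of $\kappa$ is a union of towers of Kummer
extensions of prime degrees $\ell \neq p$. Lift it to an ind-finite \'etale
$A$-algebra $A''$. Each step is a cover of type (T4) and a $\Z/\ell$-torsor, so
by descent it is injective on $\F_p$-cohomology. Hence $H^*_t(A,A^+;\F_p)$
injects into $H^*_t(A'',A^+;\F_p)$. By the first paragraph, $A''$ and the
integral closure of $A^+$ in it form a local pair. So the target is $\F_p$, in
degree zero.
\end{proof}

The last result of this section is used only to relate our theorems to
\cite{HS} and \cite{Sc}.

\begin{prop} \label{prop:HS}
Let $S$ be affine of characteristic $p$, and let $X$ be of finite type over
$S$. Then $\Tm X$ is the pro-space associated with the site $(X/S)_t$ of
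\cite{HS}.
\end{prop}

\begin{proof}
Consider the tame site of the adic space $\Spa(X,X^+)$ \cite{Hu1}. The functor
$\Spa$ takes (T3) to isomorphisms and the other generating covers to tame
covers. So $R\Gamma(\Spa(-)_t,M)$ is a sheaf on $\cP$. A cohomology class
becomes zero, or constant in degree zero, on a tame cover by affinoids, and
these come from $\cP$. A map from a local pair lifts to a member of such a
cover, since $\kappa$ has no tame extensions and $A$ is henselian. Thus the
stalks of this sheaf are $M$, and it equals $R\Gamma_t(-;M)$. For affine $U$ of
finite type over $S$, the comparison theorem \cite[Thm.~14.8]{HS} identifies
the cohomology of $\Spa(U,S)_t$ with that of $(U/S)_t$. Hence
$H^n_t(U,S;M) \cong H^n((U/S)_t,M)$, naturally in $U$.

Covers in $(X/S)_t$ also lift on local pairs, so $U \mapsto \Gamma_t(U,S;K)$ is
a sheaf on $(X/S)_t$. Its stalks are $\Gamma_t(B,S;K)$, where $B$ is a tame
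henselization of $X$. Such a ring is henselian, and its residue field has no
tame extensions for some valuation centered on $S$. Torsors on $(B,S)$ are
therefore trivial by Proposition \ref{prop:etale}(2), and the higher cohomology
vanishes by the first paragraph. By Lemma \ref{lem:acyclic}, our sheaf is the
constant sheaf $K$.
\end{proof}

\section{Compactifications}
\label{sctn:compact}

The first proposition expresses tame cohomology through Temkin's relative
Riemann--Zariski spaces \cite{T1}. Closely related statements are in
\cite{Hu2} and \cite[Thm.~1]{MRS}. We prove the form that we need, which allows
mixed characteristic.

Let $R$ be a henselian local ring over $S$ of residue characteristic $p>0$. Let
$P_0$ be proper over $R$, let $D \subset P_0$ be an effective Cartier divisor,
and let $X = P_0 - D$. A \dfn{model} is a blow-up $P$ of $P_0$ in a
quasi-coherent ideal of finite type that is trivial on $X$. The models form a
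cofiltered system. Write $P_s$ for the closed fiber of $P$ over $R$.

\begin{prop} \label{prop:compact}
The natural maps give quasi-isomorphisms
\[
\colim_P R\Gamma_\et(P_s,\F_p) \xleftarrow{\ \sim\ }
\colim_P R\Gamma_\et(P,\F_p) \xrightarrow{\ \sim\ } R\Gamma_t(X,R;\F_p).
\]
\end{prop}

\begin{proof}
The left map is proper base change. By (T2), the rule
$U \mapsto R\Gamma_t(X \times_P U,U;\F_p)$ defines an \'etale sheaf of
complexes $E_P$ on $P$. Its global sections are $R\Gamma_t(X,R;\F_p)$ by Lemma
\ref{lem:points}. Let $N_P$ be the cone of $\F_p \to E_P$. By proper base
change again, we must show that $\colim_P R\Gamma(P_s,N_P) \simeq 0$.

This colimit is the cohomology of the limit of the \'etale topoi of the $P_s$,
with coefficients in the colimit of the $N_P$ \cite[VI.8.7]{SGA4}. The limit
topos is coherent, so it has enough points. A point is a compatible system of
geometric points $y$ of the $P_s$. Put $B_0 = \colim \cO_{P,y}$, and let
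$B = \colim \cO^{sh}_{P,y}$ be its strict henselization. Let $d$ be a local
equation of $D$; it is a non-zero-divisor in all these rings. The stalk at $y$
is the cone of
\[
\F_p \to R\Gamma_t(B[1/d],B;\F_p).
\]
By Lemma \ref{lem:strict}, it suffices to show that $(B[1/d],B)$ is valuative.

Take an element $a/d^n$ of $B_0[1/d]$, with $a \in \cO_{P,y}$. The ideal
$(a,d^n)$ extends to an ideal of finite type on $P$ that contains $\cO_P(-nD)$.
Its blow-up is again a model \cite[Tag~080L]{St}. So $(a,d^n)$ is principal in
the local ring $B_0$, and it is generated by $a$ or by $d^n$. This proves that
$(B_0[1/d],B_0)$ is valuative.

Let $\m \subset B_0$ be the maximal ideal of $B_0[1/d]$. Since $d\m = \m$, the
ideal $\m B$ is also an ideal of $B[1/d]$, and $1 + \m B$ consists of units.
The quotient $B/\m B$ is the strict henselization of the valuation ring
$B_0/\m$. It is a valuation ring with the same value group, so inverting $d$ in
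it gives its fraction field. Therefore $B[1/d]$ is local with maximal ideal
$\m B$, and $B$ is the preimage of a valuation ring of the residue field.
\end{proof}

The next lemma is a form of proper base change; compare \cite{Hu2}.

\begin{lem} \label{lem:base-change}
Let $(A,A^+)$ be a local pair with $A^+$ of residue characteristic $p>0$. For a
finitely presented closed subscheme $Y$ of $\PP^n_A$, we have
\[
R\Gamma_t(Y,A^+;\F_p) \cong R\Gamma_t(Y_\kappa,V;\F_p).
\]
\end{lem}

\begin{proof}
The ring $A$ is the colimit of the rings $A^+[1/f]$ with $f \in A^+ - \m$. So
it suffices to prove the analogous statement for a closed subscheme $Y$ of
$\PP^n_{A^+[1/f]}$ and its reduction modulo $\m$. Let $P_0$ be the schematic
closure of $Y$ in $\PP^n_{A^+}$, let $\cO$ be its structure sheaf, and let $D$
be the divisor of $f$. Since $f\m = \m$, the element $f$ is a non-zero-divisor
on $\cO/\m\cO$ as well as on $\cO$.

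An ideal $J$ defining a model contains a power of $f$. It therefore contains
$\m\cO$, and $\m J^i = \m\cO$ for all $i \geq 0$. Hence reduction modulo $\m$
is a bijection between these ideals for $P_0$ and for $P_0 \otimes_{A^+} V$.
Also
\[
J^i \otimes_{A^+} V = J^i/\m\cO = (J/\m\cO)^i,
\]
so reduction commutes with blowing up. The two systems of models thus have the
same closed fibers, and Proposition \ref{prop:compact} applies.
\end{proof}

\begin{defn} \label{defn:valuation}
A \dfn{valuation pair} is a local pair $(W,V)$ such that $W$ is a valuation
ring, which is required to be perfect if it has positive characteristic.
\end{defn}

Then $V$ is a valuation ring with the same fraction field as $W$, and it is
also perfect in positive characteristic.

\begin{prop} \label{prop:valuation}
Let $E = R\Gamma_t(-;\Lambda)$, where $\Lambda$ is a finite abelian group.
\begin{enumerate}
\item If a map $F \to F'$ of presheaves of complexes on $\cP$ is a
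quasi-isomorphism on valuation pairs, then $\RHom(F',E) \cong \RHom(F,E)$.
\item Let $C$ be of finite type over $S$. If
$E(X,X^+) \to E(X \times_S C,X^+)$ is a quasi-isomorphism on valuation pairs,
then it is one on all pairs.
\end{enumerate}
\end{prop}

\begin{proof}
Enlarge the tame topology by the covers $(Y,X^+) \to (X,X^+)$ of two further
types, both stable under base change:
\begin{enumerate}
\item[(T5)] $Y$ is closed in some $\PP^n_X$, and $Y \to X$ is surjective on
points with values in any field;
\item[(T6)] $Y \to X$ is a finite universal homeomorphism.
\end{enumerate}
A point of the new topology is a local pair $(A,A^+)$ over which these covers
split. For $a,b \in A$, splitting the subscheme $\{ax=by\}$ of $\PP^1_A$ shows
that one of $a$, $b$ divides the other. Splitting $\Spec A/(a)$ for $a^2=0$
shows that $A$ is reduced. So $A$ is a valuation ring. If $pA=0$, then
splitting $\Spec A[z]/(z^p-a)$ shows that $A$ is perfect. Thus every point is a
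valuation pair.

Both claims will follow once $E$ is known to be a sheaf for the new topology,
since $E(- \times_S C,-)$ is then a sheaf too. By d\'evissage, let
$\Lambda = \F_\ell$. Given a cover of type (T5) or (T6), with \v{C}ech nerve
$Y^\bullet$, we must show that
\[
E(X,X^+) \to \operatorname{Tot} E(Y^\bullet,X^+)
\]
is a quasi-isomorphism. Under base change, this is a map of truncated tame
sheaves on the pairs over $(X,X^+)$. So we may assume that $(X,X^+)$ is a local
pair $(A,A^+)$.

If $\ell$ is invertible in $A^+$, then we are dealing with \'etale cohomology,
which has descent for proper surjections. Otherwise, $\ell$ is the residue
characteristic of $A^+$. In type (T6), each $Y^i$ is the spectrum of a finite
local $A$-algebra. By Lemma \ref{lem:strict}, the cosimplicial object is
constant with value $\F_\ell$. In type (T5), Lemma \ref{lem:base-change}
replaces our map with $E(\kappa,V) \to \operatorname{Tot} E(Y^\bullet_\kappa,V)$.
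This is a quasi-isomorphism because $Y_\kappa$ has a $\kappa$-point.
\end{proof}

\section{Finite Quotients}
\label{sctn:quotient}

Let $k$ be algebraically closed of characteristic $p$. All cohomology in this
section has coefficients in $\F_p$. Our aim is to extend Corollary
\ref{cor:purity} to wild quotient singularities. The method is classical Smith
theory \cite[Ch.~III]{Br}.

\begin{lem} \label{lem:smith}
Let a finite group $G$ act on a projective $k$-scheme $Y$. Let $\{P\}$ be a
cofiltered system of projective $G$-schemes over $Y$ of bounded dimension. If
$H^*_\et(Y) \to \colim H^*_\et(P)$ is an isomorphism, then so is
$H^*_\et(Y/G) \to \colim H^*_\et(P/G)$.
\end{lem}

\begin{proof}
Let $\pi: P \to P/G$ be the quotient map, and let $I = \pi_*\F_p$, so that
$I^G = \F_p$. If $G_p$ is a Sylow $p$-subgroup, then averaging over cosets
makes $I^G$ a natural retract of $I^{G_p}$. The latter sheaf computes the
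cohomology of $P/G_p$. So we may assume that $G$ is a $p$-group. Dividing
successively by central subgroups of order $p$, we may assume that $G$ is
cyclic of order $p$, with generator $g$.

Put $\sigma = 1-g$ and $\tau = \sigma^{p-1}$. Let $\Phi$ be the direct image on
$P/G$ of the constant sheaf on the fixed locus, with its restriction map
$I \to \Phi$. There are exact sequences
\begin{gather*}
0 \to \tau I \to I \to \sigma I \oplus \Phi \to 0, \qquad
0 \to \sigma I \to I \to \tau I \oplus \Phi \to 0, \\
0 \to \tau I \to \F_p \to \Phi \to 0.
\end{gather*}
Indeed, at a free orbit the stalks are $I = \F_p[\sigma]/(\sigma^p)$ and
$\Phi = 0$, and at a fixed point they are $I = \Phi = \F_p$. The sequences are
natural in $P$, and they exist for $Y$ too.

For any of these sheaves $J$, let $h^n(J)$ be the cohomology of the cone of
$R\Gamma(Y/G,J) \to \colim R\Gamma(P/G,J)$. It vanishes for large $n$ since the
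dimensions are bounded. By hypothesis $h^*(I) = 0$, so
\[
h^{n+1}(\tau I) \cong h^n(\sigma I) \oplus h^n(\Phi), \qquad
h^{n+1}(\sigma I) \cong h^n(\tau I) \oplus h^n(\Phi).
\]
Descending induction shows that $h^*(\tau I)$, $h^*(\sigma I)$, and $h^*(\Phi)$
vanish. The third sequence then gives $h^*(\F_p)=0$.
\end{proof}

\begin{prop} \label{prop:quotient}
Let a finite group $G$ act on a smooth projective variety $Y$, and let $U$ be a
dense $G$-stable open subscheme. Then
\[
R\Gamma_\et(Y/G,\F_p) = R\Gamma_t(Y/G,k;\F_p) \to R\Gamma_t(U/G,k;\F_p)
\]
is a quasi-isomorphism.
\end{prop}

\begin{proof}
Let $P$ range over the blow-ups of $Y$ in $G$-stable ideals that are trivial on
$U$. For $H=1$ and for $H=G$, we claim that
\[
H^*_t(U/H,k) = \colim_P H^*_\et(P/H).
\]
Apply Proposition \ref{prop:compact} to the blow-up of $Y/H$ along the
complement of $U/H$. It identifies the left side with $\colim H^*_\et(P')$,
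where $P'$ ranges over the blow-ups of $Y/H$ in ideals trivial on $U/H$. Each
$P'$ is dominated by some $P/H$: pull its ideal back to $Y$ and blow up the
product of the $G$-translates. Conversely, $P/H \to Y/H$ is proper and is an
isomorphism over $U/H$, so it is dominated by some $P'$
\cite[Tag~081T]{St}. This proves the claim.

By the case $H=1$ and Corollary \ref{cor:purity}, the system $\{P\}$ satisfies
the hypothesis of Lemma \ref{lem:smith}. That lemma and the case $H=G$ give the
result.
\end{proof}

\end{document}
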